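# Stabilisation of sumsets and the Eisenbud–Goto bound for toric varieties, up to logarithms

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $D$ be the degree minus the codimension of a projective toric variety. The toric Eisenbud–Goto conjecture predicts that its coordinate ring has regularity at most $D$. We prove the bound $O(D\log^{O(1)}2D)$ with absolute constants, and the bound $O_d(D)$ in dimension $d$. No normality, smoothness or simpliciality is assumed. The same bounds hold for the thresholds beyond which the sumsets $NA$ of a finite set $A\subset\mathbb Z^d$ have their eventual size and structure. This extends the tight one-dimensional theorem of Granville and Walker to every dimension, up to a constant factor.

## 1. Introduction

Let $A\subset\mathbb Z^d$ be finite, with $d\ge1$, and suppose that $A-A$ generates $\mathbb Z^d$. Put
$$P=\operatorname{conv}A,\qquad V=d!\operatorname{vol}P,\qquad n=|A|,\qquad c=n-d-1,\qquad D=V-c .$$
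We call $c$ the *corank* of $A$. A triangulation using all points of $A$ has at least $c+1$ maximal simplices, so $1\le D\le V$.

For large $N$, the size of $NA=A+\dots+A$ is a polynomial in $N$ [K]. Also, for large $N$,
$$NA=\bigcap_{v\text{ vertex of }P}\big(Nv+\langle A-v\rangle\big),\tag{1}$$
where $\langle\cdot\rangle$ denotes the generated monoid [N, GS]. Let $N_{\rm Kh}(A)$ and $N_{\rm Str}(A)$ be the thresholds from which these two statements hold.

Both thresholds are at most the Castelnuovo–Mumford regularity of the ring $R=\Bbbk[x_a:a\in A]/I_A$ of the monoid generated by $A\times\{1\}$. Here $\Bbbk$ is any field. The toric variety $\operatorname{Proj}R$ has degree $V$ and codimension $c$, so the Eisenbud–Goto conjecture [EG] predicts $\operatorname{reg}R\le D$. For general varieties, McCullough and Peeva [MP] showed that regularity is not bounded by any polynomial in the degree. The toric case is open.

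### Previous results

- For $d=1$, Granville and Walker [GW] proved the tight bound $N_{\rm Str}\le D$.
- When $P$ is a simplex, $N_{\rm Str}\le(d+1)V$ [CG, GShW].
- For general $A$, Granville, Smith and Walker [GSmW] proved $N_{\rm Kh}\le n^2V$ and $N_{\rm Str}\le(d+1)(n_0-d)V^2$, where $n_0$ is the number of vertices of $P$. They expect a bound like $N_{\rm Str}\le V$.
- The bound $\operatorname{reg}R\le D$ is known in special cases. These include curves [GLP], Cohen–Macaulay rings [EG], codimension two [PS], and simplicial varieties that are smooth [HH] or have one singular point and $d\ge3$ [GGG].
- In general $\operatorname{reg}R=O(ncV)$ [S2, PS], which can be of order $V^3$ in fixed dimension. The best bound in the literature in terms of $V$ alone is $V^V(V-1)$, due to Caviglia and Hilmer [CH].

Counting the points that occur in $c$ circuits turns $O(ncV)$ into $O(V^5)$. The difficulty is to reach the conjectured exponent $1$.

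### New results

All logarithms are to base 2.

**Theorem 1.** There are an absolute constant $C$, and constants $C_d$ depending only on $d$, such that every $A$ satisfies
$$\operatorname{reg}R\le C\,D\,(\log 2D)^C\qquad\text{and}\qquad \operatorname{reg}R\le C_d\,D .$$

**Corollary 2.** Both bounds hold for $N_{\rm Kh}(A)$ and for $N_{\rm Str}(A)$.

The main step concerns all initial ideals at once.

**Theorem 3.** For every term order, the regularity of $\Bbbk[x]/\operatorname{in}(I_A)$ is at most $CV(\log 2V)^C$, and also at most $C_dV$.

In particular, every reduced Gröbner basis of $I_A$ has degree $V^{1+o(1)}$ or less, uniformly in $d$. The conjectured bound for the degrees of generators is $V$ [S2, Conjecture 4.1].

If $c=1$, then $R$ is a hypersurface ring with $\operatorname{reg}R=D=V-1$. So the bounds are optimal up to the logarithmic factor, or up to the factor $C_d$. We do not prove the exact inequality $\operatorname{reg}R\le D$.

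### Method

Section 3 shows that, after projecting along a subspace of polylogarithmic dimension, $A$ has logarithmic corank. Section 4 uses this structure to round real relations to integer relations, with errors controlled by mixed volumes. Section 5 then bounds the degrees of syzygies. Sections 6–8 treat fixed dimension, the passage from $V$ to $D$, and sumsets.

Several ideas are borrowed. Rounding along circuits comes from [CGST, S1]. The pigeonhole proof of sparsity comes from [ES], and its combination with rounding from [LPSX]. The use of the Steinitz lemma comes from [EW]. Cayley decompositions controlled by a different invariant appear in [HNP].

## 2. Preliminaries

Put $\ell=\lceil\log 2V\rceil$. We write $f\lesssim g$ if $f\le C\ell^Cg$ for an absolute constant $C$.

Identify $a\in A$ with $(a,1)\in\mathbb Z^{d+1}$, and call the last coordinate the degree. For $u\in\mathbb R^A$ put $Au=\sum u_aa$. Let $L=\{z\in\mathbb Z^A:Az=0\}$, a lattice of rank $c$. Write $y\sqsubseteq z$ if each coordinate of $y$ lies between $0$ and the corresponding coordinate of $z$.

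Fix a term order. A vector $u\in\mathbb N^A$ is *standard* if $x^u\notin\operatorname{in}(I_A)$. Each nonempty fibre of $u\mapsto Au$ on $\mathbb N^A$ contains exactly one standard vector, and anything coordinatewise below a standard vector is standard. Hence:

**(S)** If $v,v'$ are standard, then no nonzero $y\in L$ satisfies $y\sqsubseteq v-v'$.

Indeed, $y^+\le v$ and $y^-\le v'$ would be distinct standard vectors in one fibre.

We use basic properties of mixed volumes [Sch], normalised by $\operatorname{MV}(P,\dots,P)=V$. For a list $F=(\delta_1,\dots,\delta_s)$ in $A-A$, put
$$V(F)=\operatorname{MV}([0,\delta_1],\dots,[0,\delta_s],P,\dots,P),$$
with $V(F)=0$ if $F$ is linearly dependent. If $F$ is independent, $V(F)$ is the index of $\mathbb ZF$ in $\mathbb RF\cap\mathbb Z^d$ times the normalised volume of the projection of $P$ along $\mathbb RF$. Monotonicity gives $V(F)\le V(F')\le V$ for $F'\subset F$.

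**Lemma 4.** Let $X\subset A$, and let $Y$ be a list in $A-A$. Suppose that the linear relations among the members of $X$ and $Y$ form a line, with primitive integer generator $g$. Then, for every sublist $F\subset Y$,
$$|g_\delta|\le V(F)\quad(\delta\in Y\setminus F),\qquad \sum_{a\in X}|g_a|\le 2V(F).$$

*Proof.* Enlarge $X$, without creating new relations, until $X\cup Y$ spans $\mathbb R^{d+1}$. By Cramer's rule, each coordinate of $g$ is bounded in absolute value by the absolute determinant of the other $d+1$ members.

For $\delta\in Y\setminus F$, this determinant is $V(F')$, where $F'\supset F$ consists of $Y\setminus\{\delta\}$ and the differences from one point of $X$ to the others. This gives the first bound.

If $Y$ is dependent, then $g$ vanishes on $X$. Otherwise project along $\mathbb RY$. The images of the simplices $X\setminus\{a\}$ with $g_a>0$ triangulate the image of $\operatorname{conv}X$. Hence $\sum_{a\in X,\,g_a>0}g_a\le V(Y)\le V(F)$. Finally $\sum_{a\in X}g_a=0$. ∎

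We also use Auerbach's lemma: a finite-dimensional normed space has a basis of unit vectors whose coordinate functionals have norm $1$.

## 3. A decomposition of polylogarithmic rank

**Lemma 5.** If $c\ge k\ge1$, then some nonzero $z\in L$ has $\|z\|_1\le2k^2V^{1/k}$.

*Proof.* Pass to a full-dimensional subset of corank $k$ and to the lattice it generates. This does not increase $V$, so we may assume $c=k$.

Let the columns of the $n\times k$ matrix $B$ be an Auerbach basis of $(L\otimes\mathbb R,\|\cdot\|_1)$. Its rows $b_a$ satisfy $\sum_a\|b_a\|_1=k$. By Hahn–Banach, $B$ has a left inverse with entries in $[-1,1]$. For $k$-subsets $\sigma\subset A$ put
$$\Delta_\sigma=|\det(b_a)_{a\in\sigma}|,\qquad \Pi_\sigma=\prod_{a\in\sigma}\|b_a\|_1.$$
Cauchy–Binet and Hadamard's inequality give $\sum\Delta_\sigma\ge k^{-k/2}$. Also $\sum\Pi_\sigma\le k^k/k!$.

Write $L=B\Gamma$, where $\Gamma\subset\mathbb R^k$ is a lattice of covolume $\kappa$. By Gale duality [DRS], the simplex $A\setminus\sigma$ has normalised volume $\kappa\Delta_\sigma$. Moreover, for generic $w\in\mathbb R^k$, the simplices $A\setminus\sigma$ with $w\in\operatorname{cone}(b_a:a\in\sigma)$ triangulate $P$.

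Choose $w$ uniformly in the unit $\ell_1$-ball. If $\Delta_\sigma\neq0$, the probability that $w$ lies in this cone is at least $2^{-k}\Delta_\sigma/\Pi_\sigma$. Taking expectations and applying Cauchy–Schwarz,
$$V\ge\kappa2^{-k}\sum_{\Delta_\sigma\ne0}\frac{\Delta_\sigma^2}{\Pi_\sigma}\ge\frac{\kappa\,k!}{(2k^2)^k}.$$
Minkowski's theorem gives a nonzero $t\in\Gamma$ with $\|t\|_1\le(\kappa\,k!)^{1/k}$. Take $z=Bt$. ∎

**Proposition 6.** There is a subspace $W$ of dimension $j\le4\ell^3$, spanned by elements of $A-A$, such that the image set $\bar A$ of $A$ modulo $W$ has corank $r<\ell$.

*Proof.* If $c\ge\ell$, Lemma 5 gives an affinely dependent set of at most $4\ell^2$ points of $A$. Its convex hull $Q$ has dimension $s<4\ell^2$ and normalised volume at least $2$. Let $P'$ be the projection of $P$ along the directions of $Q$. Then
$$V\ge\operatorname{MV}(Q[s],P[d-s])=\operatorname{Vol}(Q)\operatorname{Vol}(P')\ge2\operatorname{Vol}(P').$$
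Repeat with the image of $A$, identifying equal points. The volume at least halves each time, so there are at most $\ell$ steps. ∎

Fix such a $W$. The fibres of $A\to\bar A$ are called *classes*. A *chord* is an ordered pair $(a,a')$ of distinct points of one class. We denote it by its vector $\delta=a-a'\in W$, and put $\hat\delta=e_a-e_{a'}\in\mathbb Z^A$. The chords span $W$. The *excess* of $X\subset A$ is $|X|$ minus the number of classes meeting $X$.

**Lemma 7.** Let $Y$ contain at most one chord from each class, and let $F$ be empty or a single chord. Then
$$\sum_{\delta\in Y}V(F,\delta)\le j(r+1)V(F).$$

*Proof.* Projecting along $F$ does not change $\bar A$, so we may assume that $F$ is empty and $j\ge1$. Write $\delta_i$ for the chord of $Y$ in class $i$, and put $\delta_i=0$ if there is none.

For a polytope $Q$ parallel to $W$ and $\delta\in W$, put
$$s_\delta(Q)=\operatorname{vol}_j(Q+[0,\delta])-\operatorname{vol}_j(Q).$$
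This is $j$ times the ordinary mixed volume of $[0,\delta],Q,\dots,Q$. It is therefore monotone in $Q$ and a seminorm in $\delta$.

Let $\mathcal C=\operatorname{cone}(A)$. For $f\in\operatorname{cone}(\bar A)$, let $\mathcal C_f$ be the fibre of $\mathcal C$ over $f$. Integrating $e^{-\deg}$ over $\mathcal C$ and over $(\mathcal C+[0,\delta])\setminus\mathcal C$ gives
$$V=\int\operatorname{vol}_j(\mathcal C_f)\,e^{-\deg f}df,\qquad V(\delta)=\int s_\delta(\mathcal C_f)\,e^{-\deg f}df .$$

Triangulate $\bar A$. On the cone over a maximal simplex $\sigma$, write $f=\sum_{i\in\sigma}\xi_i\bar a_i$. The fibre $\mathcal C_f$ contains a translate of $\sum_{i\in\sigma}\xi_i[0,\delta_i]$. Linearity and monotonicity of mixed volumes give
$$\sum_{i\in\sigma}\xi_i\,s_{\delta_i}(\mathcal C_f)\le j\operatorname{vol}_j(\mathcal C_f).$$
After normalising the measure on this cone, the $\xi_i$ are independent exponential variables of mean $1$. The function $s_{\delta_i}(\mathcal C_f)$ is nondecreasing in $\xi_i$. By Chebyshev's correlation inequality, its integral is at most that of $\xi_is_{\delta_i}(\mathcal C_f)$. So the terms with $i\in\sigma$, summed over all $\sigma$, contribute at most $jV$ to $\sum_iV(\delta_i)$.

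Each $\sigma$ omits $r$ classes. Choose chords $\epsilon_1,\dots,\epsilon_j$ forming a basis of $W$ with maximal determinant. Every chord has coordinates in $[-1,1]$ in this basis, so $s_{\delta_i}\le\sum_t s_{\epsilon_t}$. The omitted classes therefore contribute at most $r\sum_tV(\epsilon_t)\le rjV$. ∎

**Lemma 8.** There is an integer $q_0\lesssim1$ such that the support of every standard vector has excess less than $q_0$.

*Proof.* Suppose the support contains $t$ disjoint chords. Choosing one endpoint of each gives $2^t$ standard vectors, so the $2^t$ subset sums of these chords are distinct.

Among these chords choose a basis $F$ of their span with maximal determinant. The subset sums have $F$-coordinates in $[-t,t]$ and lie in at most $V(F)\le V$ cosets of $\mathbb ZF$. Thus $2^t\le(2t+1)^jV$, and so $t\lesssim1$. The excess is at most twice the largest possible $t$. ∎

A point that occurs in no relation is the apex of a lattice pyramid and corresponds to a free variable. Deleting it changes neither $V$, nor $D$, nor any regularity considered here. The case $L=0$ is trivial. So through Section 5 we assume that every point occurs in a relation. Then
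$$n\lesssim V.\tag{2}$$
Indeed, $n-|\bar A|=c+j-r\le V+j$, so at most $2(V+j)$ points lie in classes with more than one element. Each singleton class occurs in a relation of $\bar A$. These relations are spanned by $r$ circuits, each with at most $2V$ points by Lemma 4.

## 4. Rounding

**Lemma 9.** Let $X\subset A$ have excess at most $q$. Let $Y$ be a list of chords with at most $q$ in each class, and let $F$ be a list of at most two linearly independent chords. Put $\Lambda=q+r+qj(r+1)$.

For every real linear relation $\gamma$ among the members of $X\sqcup Y\sqcup F$, there is an integer relation $\gamma'$ such that $\gamma'\sqsubseteq\gamma$ on $X\sqcup Y$ and
$$\sum_{a\in X}|\gamma_a-\gamma'_a|\le2\Lambda V,\qquad|\gamma_\delta-\gamma'_\delta|\le\Lambda\,V(F\setminus\{\delta\})\quad(\delta\in F).$$

*Proof.* Since $F$ is independent, a relation is determined by its restriction to $X\sqcup Y$. These restrictions form a rational subspace. Any nonzero vector of a subspace is sign-compatible with a nonzero vector of inclusion-minimal support, contained in its own support.

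Choose such a vector for $\gamma$, and scale it to a primitive integer relation $g^1$. Subtract the largest multiple of $g^1$ that changes no sign on $X\sqcup Y$. Some member $p_1\in X\sqcup Y$ of the support of $g^1$ now has coefficient zero. Repeating gives
$$\gamma=\sum_s\lambda_sg^s,\qquad\lambda_s>0,$$
with no cancellation on $X\sqcup Y$. The pivot $p_s$ occurs in $g^s$ and in no later term.

Put $\gamma'=\sum\lfloor\lambda_s\rfloor g^s$. Then $\gamma'\sqsubseteq\gamma$ on $X\sqcup Y$, and $|\gamma-\gamma'|\le\sum_s|g^s|$ coordinatewise. By minimality, Lemma 4 applies to the support of each $g^s$ together with $F$.

Consider first the $g^s$ with $p_s\in X$. Their restrictions to $X$ are linearly independent relations among the points of $X$ modulo $W$. So there are at most $q+r$ of them. Each has $\sum_X|g^s_a|\le2V$, and $|g^s_\delta|\le V(F\setminus\{\delta\})$ for $\delta\in F$.

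If $p_s\in Y$, Lemma 4 gives the better bounds $\sum_X|g^s_a|\le2V(p_s)$ and $|g^s_\delta|\le V(F\setminus\{\delta\},p_s)$. The pivots are distinct, so we can sum these bounds by applying Lemma 7 at most $q$ times. ∎

Call $h\in\{0,1\}^A$ *thin* if its support has excess at most $q_0$. Call standard vectors $v,v'$ *linked* if $A(v+h)=A(v'+h')$ for some thin $h,h'$.

A *splitting* of $z\in\mathbb Z^A$ is an expression
$$z=z^0+\sum_{\delta\in Z}t_\delta\hat\delta$$
in which $Z$ is a set of chords, the $t_\delta$ are positive integers, every term is $\sqsubseteq z$, and $z^0$ does not take both signs on any class. Any expression with the first three properties extends to a splitting, by continuing to pair positive and negative entries within classes.

**Proposition 10.** There is $K\lesssim1$ such that the following hold for all linked $v,v'$ and every splitting of $z=v-v'$.

(a) If $\delta,\epsilon\in Z$ and $\min(t_\delta,t_\epsilon)\ge K\max(V(\delta),V(\epsilon))$, then $\delta$ is a positive multiple of $\epsilon$.

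(b) $\|z\|_1\lesssim V$.

*Proof.* By (S):

$(*)$ There is no nonzero integer relation $Ay+\sum_{\delta\in Z}s_\delta\delta=0$ with $y\sqsubseteq z^0$ and $0\le s_\delta\le t_\delta$.

**Setup.** Choose a representative of each class, in $\operatorname{supp}z^0$ when possible. Let $X$ consist of these representatives and $\operatorname{supp}z^0$. Moving each entry of $h-h'$ to its representative gives
$$h-h'=\eta+\sum_{\delta\in Z'}\hat\delta .$$
Here $Z'$ is a list of chords, $\eta$ is supported on $X$, $\|\eta\|_\infty\le q_0+1$ and $\|\eta\|_1\le n$.

Put $q=5q_0^2$. By Lemma 8, $X$ has excess at most $q$, and $Z\sqcup Z'$ has at most $q$ chords in each class. Let $\Lambda$ be as in Lemma 9, and put $M=q_0+3$ and $K=2M\Lambda$. Let $\gamma$ be the relation
$$\frac1M\Big(A(z^0+\eta)+\sum_{\delta\in Z}t_\delta\delta+\sum_{\delta\in Z'}\delta\Big)=0 .$$

Suppose that $\gamma'$ is integral and $\gamma'\sqsubseteq\gamma$ on $X\sqcup Z'$. Then $\gamma'$ vanishes on $Z'$. Also $\gamma'|_X\sqsubseteq z^0$: if $\gamma'_a\neq0$, then $z^0_a$ has the same sign and $|z^0_a|\ge M|\gamma'_a|-(q_0+1)\ge|\gamma'_a|$. So to apply $(*)$ to a relation produced by Lemma 9, we need only check its coefficients on $F$.

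**(a)** Suppose $\delta,\epsilon$ are independent. Apply Lemma 9 with $F=(\delta,\epsilon)$, taking for $Y$ all the other chords of $Z\sqcup Z'$. Then
$$|\gamma'_\delta-t_\delta/M|\le\Lambda V(\epsilon)\le t_\delta/(2M).$$
So $0<\gamma'_\delta\le t_\delta$, and likewise for $\epsilon$. This contradicts $(*)$.

Suppose instead that $\delta=pw$ and $\epsilon=-p'w$, with $w$ primitive and $p,p'>0$. Then $p\le V(\delta)\le t_\epsilon$ and $p'\le V(\epsilon)\le t_\delta$. The relation $p'\delta+p\epsilon=0$ contradicts $(*)$.

**(b)** Apply Lemma 9 with $F$ empty. By $(*)$ we get $\gamma'=0$. Hence $\|z^0\|_1\le2M\Lambda V+n\lesssim V$.

For $m$ a power of $2$, let $Z_m=\{\delta\in Z:m\le t_\delta<2m\}$. It suffices to prove $m|Z_m|\lesssim V$, since then only $O(\ell)$ of these sets are nonempty.

Lemma 7 gives $\sum_{\delta\in Z}V(\delta)\le\Lambda V$. So at most $K\Lambda V/m$ members of $Z_m$ have $V(\delta)>m/K$. Let $Z^*$ be the set of the others, and assume it is nonempty. By (a), its members have the form $\delta=p_\delta w$ for one primitive $w$, with $1\le p_\delta\le m$. Let $\delta_0\in Z^*$ have the smallest multiplier $p_0$. Then
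$$\sum_{\delta\in Z^*}t_\delta\delta=T\delta_0,\qquad T=\sum_{\delta\in Z^*}t_\delta p_\delta/p_0\ge m|Z^*|.$$

Suppose $T>2M\Lambda V$. In $\gamma$, replace the terms of $Z^*$ by $(T/M)\delta_0$, and apply Lemma 9 with $F=(\delta_0)$. The resulting integer coefficient $T'$ of $\delta_0$ satisfies $|T'-T/M|\le\Lambda V$. Hence $0<T'\le T/2$.

Regard each copy of $\delta_0$ as a coin of value $1$. For every other $\delta\in Z^*$, regard $p_0$ copies of $\delta$ as a coin of value $p_\delta$. There are $\lfloor t_\delta/p_0\rfloor\ge t_\delta/(2p_0)$ such coins. The total value is at least $T/2$, and no coin is worth more than the number $t_{\delta_0}$ of unit coins. So $T'$ can be paid exactly. That is, $T'\delta_0=\sum_{Z^*}s_\delta\delta$ with integers $0\le s_\delta\le t_\delta$, which contradicts $(*)$.

Thus $m|Z^*|\le T\le2M\Lambda V$. ∎

## 5. The dimension-free bound in Theorem 3

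Let $\mathbf b\in\mathbb N^A$ be a multidegree in which $\Bbbk[x]/\operatorname{in}(I_A)$ has a nonzero Betti number. It suffices to bound $\|\mathbf b\|_1$. Put $u=\mathbf b-1_{\operatorname{supp}\mathbf b}$. By (2), it suffices to show $\|u\|_1\lesssim V$.

The Koszul complex in degree $\mathbf b$ is the augmented cochain complex of the simplicial complex
$$\{G\subset\operatorname{supp}\mathbf b:\ u+1_G\text{ is standard}\}.$$
It is not exact, so this simplicial complex is neither void nor a cone. Therefore $u$ is standard, and each $a\in\operatorname{supp}u$ has a vector $h^a\in\{0,1\}^A$ with $h^a_a=1$ such that
$$u+h^a-e_a\text{ is standard and }u+h^a\text{ is not.}\tag{3}$$
By Lemma 8, $h^a$ is thin.

Let $v^a$ be the standard vector in the fibre of $u+h^a$. Then $v^a_a=0$, since otherwise $v^a-e_a$ and $u+h^a-e_a$ would be distinct standard vectors in one fibre. The vectors $u$ and $v^a$ are linked. So are any two $v^a$ and $v^b$, because $A(v^a+h^b)=A(v^b+h^a)$. Proposition 10(b) gives
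$$u_a\le\|u-v^a\|_1\lesssim V.\tag{4}$$

For $m$ a power of $2$, let $E=\{a:m\le u_a<2m\}$. By (4), we need only consider $m\lesssim V$, and it suffices to prove $|E|\lesssim V/m$. We make three deletions from $E$, each removing $\lesssim V/m$ points.

**First deletion.** Remove each $a$ whose class contains another point of $\operatorname{supp}u$. There are at most $2q_0$ of these. The remaining points lie in distinct classes.

**Second deletion.** Let $\pi^a\in\mathbb R^{\bar A}$ be obtained by summing $u+h^a-v^a$ over each class. It is a relation of $\bar A$, and $\|\pi^a\|_1\lesssim V$ by (2) and (4).

The relations of $\bar A$ form an $r$-dimensional space. An Auerbach basis of it gives weights $w_i\ge0$ with $\sum w_i=r$ and $|\pi_i|\le w_i\|\pi\|_1$ for every relation $\pi$. Writing $[a]$ for the class of $a$, it follows that $\lesssim V/m$ points satisfy $|\pi^a_{[a]}|>m/2$. Remove them.

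For each remaining $a$, the entries of $v^a$ on $[a]$ sum to at least $m/2$. Put $\rho=m/(4q_0)$. By Lemma 8, some $a'\in[a]$ has $v^a_{a'}\ge2\rho$. Then $a'\ne a$ and $u_{a'}=0$. Let $\delta_a$ be the chord $a-a'$.

**Third deletion.** Remove each $a$ with $V(\delta_a)>\rho/K$. By Lemma 7 there are $\lesssim V/m$ of these.

Let $E'$ be the remaining set. For distinct $a,b\in E'$, draw an arc $b\to a$ if $|u_a-v^b_a|>\rho$ or $v^b_{a'}>\rho$. By (4), all out-degrees are at most some $\Theta\lesssim V/m$. The underlying graph is therefore $(2\Theta+1)$-colourable.

Suppose there is no arc between $a$ and $b$ in either direction. Then $z=v^b-v^a$ satisfies
$$z_a\ge\rho,\qquad z_{a'}\le-\rho,\qquad z_b\le-\rho,\qquad z_{b'}\ge\rho .$$
So $z$ has a splitting in which the chords $\delta_a$ and $-\delta_b$ both have multiplicity at least $\rho$. By Proposition 10(a), $\delta_a$ is a negative multiple of $\delta_b$.

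Three nonzero vectors cannot be pairwise negative multiples of each other. So each colour class has at most two points, and $|E'|\le2(2\Theta+1)\lesssim V/m$. ∎

## 6. The fixed-dimension bound in Theorem 3

**Lemma 11.** For every standard $u$ there is an affinely independent set $\sigma\subset A$ with $\sum_{a\notin\sigma}u_a\le V-1$.

*Proof.* Choose a generic weight $\omega$ such that each standard vector minimises $\omega$ on its fibre [S1]. For $f\in\operatorname{cone}(A)$, there is a unique real $y(f)\ge0$ that minimises $\omega\cdot y$ subject to $Ay=f$. Its support is a simplex of the regular triangulation defined by $\omega$.

Fix a generic $\theta\in\mathbb R^{d+1}$. A *state* is a point $f\in(\theta+\mathbb Z^{d+1})\cap\operatorname{cone}(A)$ such that all entries of $y(f)$ are less than $1$. The support $\sigma(f)$ of $y(f)$ is then a maximal simplex. Each maximal simplex accounts for as many states as its normalised volume, so there are exactly $V$ states.

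Start at any state, and regard $u$ as a multiset. At a state $f$, if some unused element $a$ of $u$ lies outside $\sigma(f)$, use it. Write $y(f+a)=y(f')+o$, with $f'$ a state and $o\in\mathbb N^A$, and move to $f'$. The vector $y(f)+e_a$ has $d+2$ nonzero entries, so it is not optimal. Thus
$$f+a=f'+Ao,\qquad \omega\cdot y(f)+\omega_a>\omega\cdot y(f')+\omega\cdot o .$$

If a state recurred, summing around the cycle would give $p\le u$ and $p'\in\mathbb N^A$ with $Ap=Ap'$ and $\omega\cdot p>\omega\cdot p'$. This is impossible because $p$ is standard. So the process stops after at most $V-1$ steps, and then all unused elements lie in $\sigma(f)$. ∎

Next let $g$ be a minimal nonstandard vector, of degree $N$, and let $g'$ be the standard vector in its fibre. Pair their elements to obtain $N$ vectors of $A-A$ with sum zero. No nonempty proper subfamily sums to zero. Otherwise $g$ would split into two standard parts, each equal to the corresponding part of $g'$, and so $g=g'$.

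Choose a basis $F\subset A-A$ of $\mathbb R^d$ with maximal determinant. All of $A-A$ has $F$-coordinates in $[-1,1]$. The Steinitz lemma (see [EW]) says that a zero-sum family in the unit ball of a $d$-dimensional norm can be ordered with all partial sums of norm at most $d$. We obtain $N$ distinct lattice points with $F$-coordinates in $[-d,d]$. Hence $N\le(2d+1)^dV$.

Now let $\mathbf b$ and $u$ be as in Section 5. By (3), for each $a\in\operatorname{supp}u$ some minimal nonstandard vector has $a$-coordinate $u_a+1$. Lemma 11 and $n\le V+d$ give
$$\|\mathbf b\|_1\le n+(V-1)+(d+1)(2d+1)^dV=O_d(V).$$
This completes the proof of Theorem 3. ∎

## 7. From $V$ to $D$: proof of Theorem 1

Passing to an initial ideal cannot decrease regularity. So Theorem 3 implies Theorem 1 when $V\le4D+1$. The remaining sets have a special form.

**Lemma 12.** If $V>4D+1$, then, after a change of basis of $\mathbb Z^{d+1}$,
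$$A=\bigcup_{i=1}^d\{e_i\}\times A_i,\qquad\{0,b_i\}\subset A_i\subset\{0,1,\dots,b_i\}.\tag{5}$$

*Proof.* This is clear for $d=1$, so let $d\ge2$. Take a smooth projective complex toric variety $S_d$ on which $P$ defines a big, base-point-free line bundle $H$. Cutting by general sections gives smooth irreducible varieties $S_d\supset\dots\supset S_2\supset S_1$.

Kawamata–Viehweg vanishing gives $H^1(S_i,\mathcal O)=0$ for $i\ge2$. Hence
$$h^0(S_1,H)=|P\cap\mathbb Z^d|-d+1\ge c+2>V/2+1 .$$
The bundle $H|_{S_1}$ has degree $V$, so it is nonspecial by Clifford's theorem. The genus of $S_1$ is therefore $g=V+1-h^0(S_1,H)\le D-1$.

The curve $S_1\subset S_2$ has self-intersection $V>4g+5$. By Hartshorne's theorem [H], a smooth surface containing such a curve is birational to a ruled surface over that curve. Thus $g=h^1(S_2,\mathcal O)=0$, and $|P\cap\mathbb Z^d|=V+d$.

This says that the $h^*$-polynomial of $P$ has degree at most $1$. By Batyrev–Nill [BN], such a polytope is either a Lawrence prism or an exceptional simplex of normalised volume $4$. Since $V>5$, it is a Lawrence prism, which gives (5). ∎

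Assume (5). After deleting pyramid apexes, we may assume that all $b_i\ge1$. Let $\mu_i=b_i+1-|A_i|$ and $\mu=\sum\mu_i$. Since $V=\sum b_i$, we have $D=\mu+1$. We will prove
$$\operatorname{reg}R=O\big(D\log(2\min(d,D))\big),\tag{6}$$
which completes the proof of Theorem 1.

**Lemma 13.** Let $b,\nu\ge1$ be integers. Let $\{0,d_i\}\subset B_i\subset\{0,\dots,d_i\}$, where each $B_i$ omits at most $\nu$ integers of its interval. If $\sum d_i\ge10\nu b$, then $\sum B_i$ contains $pb$ for some integer $1\le p\le2\nu$.

*Proof.* If some $d_i\ge2\nu b$, then $B_i$ contains one of $b,2b,\dots,(\nu+1)b$.

If at least $b$ of the $d_i$ are positive, take the least positive elements of $b$ such sets. Each is at most $\nu+1$, and some nonempty subsum is divisible by $b$.

Otherwise discard the sets with $d_i<4\nu$. The remaining $d_i$ sum to more than $6\nu b$, and there are at least two of them, say $d_1,d_2$. Each integer in $[2\nu,d_1+d_2-2\nu]$ has at least $2\nu+1$ representations in $[0,d_1]+[0,d_2]$, so it lies in $B_1+B_2$. The other sets have consecutive differences at most $\nu+1$. Adding them gives all integers in $[2\nu,\sum d_i-2\nu]$, including $2\nu b$. ∎

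Let $x_i,y_i$ be the variables of $0,b_i\in A_i$. The ring $R$ is graded by pairs $(\mathbf N,t)$, and such a degree occurs exactly when $t\in\sum N_iA_i$.

**Lemma 14.** Let $G$ be a set of $k\geq 1$ indices, and let $\nu\ge1$ be an integer with $\mu\le k\nu$. Suppose that $\mu_i\le\nu$ and $N_i\ge40\nu$ for all $i\in G$. Label the indices so that $1\in G$ and $b:=b_1=\min_{i\in G}b_i$. Then the Koszul complex of $R$ on $x_1,y_1$ is exact in every degree $(\mathbf N,t)$.

*Proof.* A *representation* of $t$ consists, for each $i$, of a block of $N_i$ terms from $A_i$, with total sum $t$. We may assume that one exists.

As in [GW], block $1$ can be rewritten to have at most $\mu_1+1\le2\nu$ terms outside $\{0,b\}$, without losing any term $0$ or $b$. Indeed, given $\mu_1+2$ such terms, consider their $\mu_1+1$ initial sums of length at least two. Either two are congruent modulo $b$, or one is congruent to an element of $A_1$. In both cases, some group of at least two of these terms can be replaced by one element of $A_1$ together with copies of $0$ and $b$.

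So some representation uses $0$ or $b$ in block $1$. Exactness can then fail only if some representation uses $0$ there, some uses $b$, and none uses both. Assume this. We obtain a representation $\mathcal H$ with at least $N_1-2\nu$ terms $b$ in block $1$, and a representation $\mathcal L$ with at least $N_1-2\nu$ terms $0$ there. We also have:

$(\dagger)$ In $\mathcal H$, the other blocks cannot be changed so that their total increases by $pb$ with $1\le p\le2\nu$.

Otherwise, replacing $p$ terms $b$ by $0$ in block $1$ would give a representation using both.

Define the *room* of a term $a\in A_i$ to be $b_i-a$. Its possible increases form a set as in Lemma 13. By $(\dagger)$, every block in $G$ has total room less than $10\nu b$ in $\mathcal H$; for block $1$ this is immediate. Symmetrically, every block in $G$ has sum less than $10\nu b$ in $\mathcal L$.

So the blocks in $G$ contribute at least $20k\nu b$ more to $\mathcal H$ than to $\mathcal L$. The blocks outside $G$ therefore have total room at least $20k\nu b$ in $\mathcal H$. By Lemma 13, with $k\nu$ in place of $\nu$, we can increase their total by $pb$ for some $1\le p\le2k\nu$.

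While $p>2\nu$, use Lemma 13 to decrease the total of the blocks in $G\setminus\{1\}$ by $p'b$ with $1\le p'\le2\nu$, and replace $p$ by $p-p'$. The lemma always applies: here $k\ge2$, and this total starts above $30(k-1)\nu b$ and falls by at most $2k\nu b$. We end with $1\le p\le2\nu$, contradicting $(\dagger)$. ∎

*Proof of (6).* Let $\bar R$ be the ring obtained by replacing each $A_i$ with $\{0,\dots,b_i\}$. It is the ring of a rational normal scroll, so $\operatorname{reg}\bar R\le1$. We may assume $\mu\ge1$. Since
$$\operatorname{reg}R\le\max\big(1,\operatorname{reg}(\bar R/R)+1\big),$$
it suffices to bound $\operatorname{reg}(\bar R/R)$.

Call $i$ *full* if $\mu_i=0$. The set $\sum_{i\text{ not full}}N_iA_i$ has consecutive differences at most $\mu+1$. So $\bar R/R$ vanishes in degree $(\mathbf N,t)$ whenever $\sum_{i\text{ full}}N_i\ge\mu$.

Let $T$ be the polynomial ring on the variables $x_i,y_i$ with $i$ not full. The module $\bar R/R$ is finite over the ring on all the $x_i,y_i$, and the full variables act nilpotently. So it is finite over $T$, and its regularity can be computed over $T$.

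Let $(\mathbf N,t)$ be a degree in which $\operatorname{Tor}^T(\bar R/R,\Bbbk)\ne0$. Then $\sum_{i\text{ full}}N_i<\mu$. Also, the Koszul complex of $R$ or of $\bar R$ on the variables of $T$ is not exact in this degree.

There are $s\le\min(d,\mu)$ indices that are not full. Sort their $N_i$ as $N_{(1)}\ge\dots\ge N_{(s)}$. For $l\le s$ put $\nu=\lceil2\mu/l\rceil\le3\mu/l$. We claim that $N_{(l)}<42\nu$.

If not, let $G$ consist of those of the first $l$ indices that have $\mu_i\le\nu$. Then $|G|\ge l/2$, so $\mu\le|G|\nu$. Subtracting the degrees of distinct variables of $T$ lowers each $N_i$ by at most $2$. So in every degree obtained this way, the Koszul complex on $x_1,y_1$ is exact by Lemma 14, or is zero. This holds for both $R$ and $\bar R$. Filtering by the remaining variables shows that both full Koszul complexes are exact in degree $(\mathbf N,t)$, a contradiction.

Therefore $\sum_iN_i\le\mu+126\mu\sum_{l\le s}1/l$, which proves (6). ∎

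## 8. Proof of Corollary 2

Let $\mathfrak m$ be the homogeneous maximal ideal of $R$, and let $N\ge\operatorname{reg}R$. Since $R$ is a domain, $H^0_{\mathfrak m}(R)=0$. By the definition of regularity, $H^i_{\mathfrak m}(R)_N=0$ for all $i\ge1$. The Grothendieck–Serre formula shows that $|NA|=\dim R_N$ equals the Hilbert polynomial at $N$.

The variables $x_v$ of the vertices of $P$ generate an $\mathfrak m$-primary ideal. Their Čech complex gives
$$H^1_{\mathfrak m}(R)=\Big(\bigcap_vR[x_v^{-1}]\Big)\Big/R .$$
The monomials of degree $N$ in $R[x_v^{-1}]$ correspond to the points of $Nv+\langle A-v\rangle$. So $H^1_{\mathfrak m}(R)_N=0$ is exactly (1).

Both thresholds are thus at most $\operatorname{reg}R$, and Theorem 1 applies. ∎
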